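\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\sign}{\operatorname{sign}}

\title[Smooth pseudo-isotopy of Dehn twists on 3-manifolds]{SMOOTH PSEUDO-ISOTOPY OF THE DEHN TWIST ON A CONNECTED SUM OF 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kwasik and Schultz showed that the Dehn twist along the neck of a connected sum of two metacyclic prism manifolds is topologically pseudo-isotopic to the identity, although it is not isotopic to the identity. We use the $\Pin$-equivariant Bauer--Furuta invariant of a finite cover to show that it is not smoothly pseudo-isotopic to the identity. More generally, we prove that smooth pseudo-isotopy implies isotopy for every closed orientable 3-manifold. We also show that the mapping torus of one such twist is homeomorphic, but not diffeomorphic, to a product.
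\end{abstract}

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is \emph{smoothly pseudo-isotopic} to the identity if some diffeomorphism of $M\times I$ restricts to the identity on $M\times\{0\}$ and to $f$ on $M\times\{1\}$. Allowing homeomorphisms of $M\times I$ gives the topological version of this relation. Whether pseudo-isotopy implies isotopy is a basic question about $M$, and the answer depends on the dimension:
\begin{itemize}
\item In dimensions at least five it does when $M$ is simply connected, by Cerf \cite{Cerf}. It often fails otherwise, by Hatcher--Wagoner \cite{HatcherWagoner}.
\item In dimension four the smooth statement fails for simply connected manifolds, by Ruberman \cite{Ruberman}, and even for $S^4$, by Kang--Park--Taniguchi \cite{KPT}. Orson--Powell--Randal-Williams \cite{OPRW} found diffeomorphisms of closed 4-manifolds that are topologically but not smoothly pseudo-isotopic to the identity.
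\end{itemize}
In dimension three, smooth and topological isotopy are the same relation. Pseudo-isotopies are four-dimensional, however, so the two categories may differ. For closed orientable 3-manifolds the following is known:
\begin{itemize}
\item If $M$ is prime, then homotopic diffeomorphisms are isotopic. This combines geometrization with the work of many authors; see the survey \cite{Survey}.
\item Call $S^3/\Gamma$ a \emph{metacyclic prism manifold} if $\Gamma$ is not cyclic but has cyclic Sylow 2-subgroups. Let $\delta$ be the Dehn twist along the neck of a connected sum of two such manifolds. Hendriks \cite{Hendriks} proved that $\delta$ is homotopic to the identity. Friedman--Witt \cite{FW} proved that it is not isotopic to the identity.
\item Kwasik--Schultz \cite{KS} used topological surgery to prove that $\delta$ is topologically pseudo-isotopic to the identity. So topological pseudo-isotopy does not imply isotopy.
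\end{itemize}
This leaves the smooth category undecided. The first part of the following question appears in the problem list \cite{K3}.

\begin{ques}\label{ques}
Is there a diffeomorphism of a closed 3-manifold that is topologically but not smoothly pseudo-isotopic to the identity? Does smooth pseudo-isotopy imply isotopy in dimension three?
\end{ques}

We answer the first part, and we answer the second for all closed orientable 3-manifolds.

\begin{thm}[Main Theorem]\label{thm: main}
Let $M$ be a closed orientable 3-manifold. Every diffeomorphism of $M$ that is \textbf{smoothly} pseudo-isotopic to the identity is isotopic to the identity.
\end{thm}

\begin{cor}\label{cor: twist}
Let $Y_1,Y_2$ be metacyclic prism manifolds. The Dehn twist $\delta$ along the neck of $Y_1\#Y_2$ is topologically pseudo-isotopic to the identity, but not smoothly so.
\end{cor}

The same method distinguishes the mapping torus of $\delta$ from a product. Let $Q_{12}\subset SU(2)$ be the binary dihedral group of order $12$.

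\begin{thm}\label{thm: torus}
Let $M=(S^3/Q_{12})\#(S^3/Q_{12})$. The mapping torus $M_\delta$ is homeomorphic to $S^1\times M$ but not diffeomorphic to it.
\end{thm}

The topological halves of Corollary \ref{cor: twist} and Theorem \ref{thm: torus} are the theorem of Kwasik--Schultz. The smooth halves are new.

Our starting point is Lin's study \cite{Lin} of the Dehn twist on $K3\#K3$, which builds on work of Kronheimer--Mrowka \cite{KM}. There the twist is viewed as a switch between the two spin structures on $S^1\times(\text{one summand})$. The element $j\in\Pin$ detects this switch in a situation where the $S^1$-equivariant invariant cannot, and a transfer argument controls the resulting class. We follow this plan one dimension lower. Our invariant is the degree of the monopole map of a finite cover on the fixed points of a subgroup that involves $j$. These fixed points are Nakamura's $\mathrm{Pin}^-(2)$-monopoles \cite{Nakamura}. Absolute values of degrees of this kind were introduced by Miyazawa \cite{Miyazawa} and were applied to mapping classes of $S^4$ in \cite{KPT}. In all our examples the absolute value is $1$, so the information lies in the sign, and the main point is to make that sign canonical. Playing a monopole count against an index-theoretic correction is also the idea behind the invariant of Mrowka--Ruberman--Saveliev \cite{MRS}.

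Here is an outline of the proof. Let $Y=S^3/\Gamma$ be a metacyclic prism manifold, and let $\s^+$ and $\s^-$ be the periodic and antiperiodic spin structures on $S^1\times Y$. By passing to a covering space, we turn a smooth pseudo-isotopy into a diffeomorphism
\begin{equation}\label{eq: swap}
F:(S^1\times Y)\#\Sigma\to S^1\times Y,\qquad F^*\s^+\cong\s^-,
\end{equation}
where $\Sigma$ is a homotopy 4-sphere. A homomorphism $\Gamma\to\Pin$ gives a quaternionic representation $V$ and a monopole map whose linear part contains the real Dirac operator twisted by $V$. On a subgroup of odd index, $V$ agrees with a representation $V_0$ whose Dirac operator is complex linear. The transfer then gives a canonical orientation, and hence an integer-valued degree. A computation with eta invariants shows that
\[
\deg(S^1\times Y,\s^+)=-1,\qquad \deg(S^1\times Y,\s^-)=+1.
\]
The summand $\Sigma$ does not change these numbers, so (\ref{eq: swap}) is impossible. Irreducible summands of other types are handled by spin bordism.

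We do not treat non-orientable 3-manifolds or 3-manifolds with boundary. Also, in contrast with \cite{Lin}, our degree is no longer defined after a connected sum with $S^2\times S^2$. So we obtain no information on how many stabilizations are needed to make the manifolds of Theorem \ref{thm: torus} diffeomorphic.

Section 2 collects the facts we use about 3-manifolds, Dirac operators and the monopole map. Section 3 contains the proofs.

\section{Background Knowledge}

\subsection{Background on 3-manifolds}

The Dehn twist along an embedded $S^2\times[0,1]$ rotates $S^2\times\{r\}$ by the angle $2\pi r$ about a fixed axis. It acts trivially on the fundamental group. It changes a spin structure by the mod 2 class dual to the sphere. If the sphere separates, then each lift of the twist to the spin bundle equals $+1$ on one side and $-1$ on the other.

We write $Y^\circ$ for $Y$ minus an open ball. A closed connected oriented 3-manifold $M$ is obtained from a sphere with holes $S$ by attaching pieces $Y_1^\circ,\dots,Y_k^\circ$ and some copies of $S^2\times I$, where each $Y_i$ is irreducible and different from $S^3$. Let $\delta_i$ be the twist supported in a collar of $\partial Y_i^\circ$ inside $S$. Let $\sigma_1,\dots,\sigma_l$ be the twists supported in the copies of $S^2\times I$.

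\begin{fact}[{\cite{McCullough}, \cite[Proposition 2.1]{HW}, with geometrization; see also \cite{Survey}}]\label{fact: twists}
An orientation-preserving diffeomorphism of $M$ that induces an inner automorphism of $\pi_1(M)$ is isotopic to a product of some of the $\delta_i$ and $\sigma_j$. Up to isotopy these twists commute and have order at most two, the product $\delta_1\cdots\delta_k$ is trivial, and $\delta_i$ is trivial if $Y_i$ is a lens space.
\end{fact}

\begin{fact}[Geometrization and \cite{Wolf}]\label{fact: types}
A closed oriented irreducible 3-manifold is of one of the following types:
\begin{enumerate}
\item a lens space (we include $S^3$);
\item an aspherical manifold, with universal cover $\R^3$;
\item $S^3/\Gamma$, where the Sylow 2-subgroups of $\Gamma$ are generalized quaternion;
\item a metacyclic prism manifold.
\end{enumerate}
Up to orientation, the manifolds in (4) are the quotients $S^3/\Gamma$, where $\Gamma\subset U(2)$ is generated by
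\begin{equation}\label{eq: group}
a=\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad x=\begin{pmatrix}0&1\\ \omega&0\end{pmatrix}.
\end{equation}
Here $n\ge3$ is odd, $q\geq1$ is prime to $n$, and $\zeta$ and $\omega$ are primitive roots of unity of orders $n$ and $2q$.
\end{fact}

The group (\ref{eq: group}) has order $4qn$ and presentation $\langle a,x\mid a^n,\ x^{4q},\ xax^{-1}a\rangle$. The case $n=3$, $q=1$ is $Q_{12}$. Spin structures on $S^3/\Gamma$ correspond to characters $\kappa$ of $\Gamma$ with $\kappa^2=\det$. Every such character satisfies
\begin{equation}\label{eq: kappa}
\kappa(a)=1,\qquad \kappa(x^2)=-\omega.
\end{equation}

Given a spin structure on a 3-manifold $Y$, we write $\s^+$ for the product spin structure on $S^1\times Y$, whose spinors are periodic along $S^1$. We write $\s^-$ for the one whose spinors are antiperiodic. The latter extends over $D^2\times Y$.

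\subsection{Background on real Dirac operators}

Spinor bundles in dimensions three and four are quaternionic. If $E$ is a quaternionic bundle with a connection, then the complex tensor product of $E$ with a spinor bundle has a real structure. We write $D_E$ (in dimension four) and $A_E$ (in dimension three) for the twisted Dirac operators on the real sections. Their complexifications are the usual twisted Dirac operators. All operators $D_E$ on closed manifolds in this paper have index zero.

The determinant line of an invertible real operator has a \emph{tautological} orientation. The determinant line of a complex linear Fredholm operator has a \emph{complex} orientation, which is the tautological one when the operator is invertible. Let $D_s$, $s\in[0,1]$, be a path of real Fredholm operators with invertible endpoints. We set $\sign(D_s)=+1$ if transport along the path matches the two tautological orientations, and $\sign(D_s)=-1$ otherwise. For a path of self-adjoint operators this sign is $(-1)^{\mathrm{SF}}$, where $\mathrm{SF}$ is the spectral flow.

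The next fact is a case of the gluing theorem for determinant lines; see \cite[Chapter 3]{Donaldson} or \cite[Section 20]{KMbook}.

\begin{fact}\label{fact: gluing}
Let $U_1,U_2$ be spin 4-manifolds with cylindrical ends on the same closed 3-manifold of positive scalar curvature. Let $X_T$ be obtained by joining them along a neck of length $T$. Consider a path of connections on a quaternionic bundle over $U_1$ that are the product connection on the end, and extend them trivially over $U_2$. Suppose that the untwisted Dirac operator of $U_2$ is invertible, and that the path of twisted Dirac operators on $U_1$ has invertible endpoints. Then, for large $T$, the path on $X_T$ has invertible endpoints and has the same sign as the path on $U_1$.
\end{fact}

We also need the Atiyah--Patodi--Singer formula for spectral flow \cite{APS}, together with the formula for eta invariants of spherical space forms \cite{APS,BG}.

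\begin{fact}\label{fact: APS}
Let $Y=S^3/\Gamma$, with $\Gamma\subset U(2)$, carry the round metric and the spin structure given by $\kappa$. Consider a path of unitary connections on a bundle over $Y$ whose endpoints are flat, with holonomy representations $W_0$ and $W_1$. Suppose that the Chern--Weil form $\mathrm{ch}_2$ of the path has integral zero over $I\times Y$. Then the spectral flow of the twisted Dirac operators is
\[
\pm\frac1{|\Gamma|}\sum_{g\ne1}\bigl(\chi_{W_0}(g)-\chi_{W_1}(g)\bigr)\frac{\kappa(g)}{\det(1-g)}.
\]
\end{fact}

\subsection{The Pin(2)-equivariant monopole map of a finite cover}\label{sec: monopole}

Let $\Pin=S^1\cup jS^1\subset\HH$. Fix a group $\Gamma$ as in (\ref{eq: group}), and define homomorphisms $\varphi,\varphi_0:\Gamma\to\Pin$ by
\[
\varphi(a)=\zeta^2,\quad\varphi(x)=j,\qquad\qquad\varphi_0(a)=1,\quad\varphi_0(x)=j.
\]
Let $V$ and $V_0$ be the corresponding representations of $\Gamma$ on $\HH$. Let $\ell$ be the one-dimensional real representation on which $a$ acts by $1$ and $x$ acts by $-1$.

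\begin{defi}
A triple $(X,\s,h)$ is \emph{admissible} if $(X,\s)$ is a closed connected spin 4-manifold of signature zero and $h:\pi_1(X)\to\Gamma$ is a surjection with $H^*(X;\ell)=0$. Here $h$ is used to regard representations of $\Gamma$ as flat bundles on $X$.
\end{defi}

Choose a metric on $X$, and let $\widetilde X$ be the $\Gamma$-cover defined by $h$. The monopole map of $\widetilde X$, whose stable homotopy class is the Bauer--Furuta invariant \cite{BF}, is equivariant for $\Pin\times\Gamma$. Restrict it to the fixed points of the subgroup $\{(\varphi(g),g):g\in\Gamma\}$. The fixed forms are the forms on $X$ with values in $i\ell$, and the fixed spinors are the real sections of $S^\pm\otimes V$. We obtain a map
\begin{equation}\label{eq: SW}
\mathcal{SW}(b,\psi)=\bigl(d^*b,\ d^+b-\mu(\psi),\ D_V\psi+b\cdot\psi\bigr),
\end{equation}
where $\mu$ is the usual quadratic term. Over a simply connected open set, its last two components are the ordinary Seiberg--Witten equations.

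Since $H^*(X;\ell)=0$, there are no fixed harmonic forms, and $(d^*,d^+)$ is an isomorphism. By \cite[Proposition 3.1]{BF}, preimages of bounded sets under (\ref{eq: SW}) are bounded, uniformly over compact families of metrics. So finite-dimensional approximation turns (\ref{eq: SW}) into a map between spheres of the same dimension. The usual properties of the degree give the following.

\begin{fact}\label{fact: degree}
An orientation of $\det D_V$ determines an integer, the degree of $\mathcal{SW}$. It is constant along any path of metrics, provided the orientation is transported along the path.

Suppose that $\mathcal{SW}^{-1}(0,\eta,0)$ is a single point $(b,0)$, and that $D_V+tb$ is invertible for all $t\in[0,1]$. Then the degree is $+1$ for the tautological orientation of $\det D_V$. By the Weitzenb\"ock formula, this applies with $\eta=0$ to any metric of positive scalar curvature.
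\end{fact}

\section{Proof of the Main Theorem}

\subsection{The Key Proposition}

In this subsection we decide when a diffeomorphism as in (\ref{eq: swap}) can exist (Proposition \ref{pro: key}). Until that proposition, $\Gamma$ is the group (\ref{eq: group}).

We begin by orienting $\det D_V$. Let $B=S^7/\Gamma$, where $\Gamma$ acts diagonally on $\C^2\oplus\C^2$, and regard $V$ and $V_0$ as flat bundles on $B$.

\begin{lem}\label{lem: transfer}
There are an odd integer $N>0$, an integer $m\geq0$, and an isomorphism of quaternionic bundles over $B$
\[
\theta:V^{\oplus N}\oplus\HH^m\to V_0^{\oplus N}\oplus\HH^m.
\]
\end{lem}

\begin{proof}
Put $y=[V]-[V_0]\in KSp(B)$. Consider the $n$-fold covering $\pi:S^7/\langle x\rangle\to B$. Since $\varphi(x)=\varphi_0(x)$, we have $\pi^*y=0$. Applying the transfer gives
\[
0=\pi_!\pi^*y=\pi_!(1)\cdot y.
\]
The class $\pi_!(1)\in KO(B)$ has rank $n$, so it equals $n+\nu$ with $\nu$ nilpotent. For large $r$ we get $n^ry=(-\nu)^ry=0$. Take $N=n^r$.
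\end{proof}

We fix $\theta$ once and for all. On $E=V^{\oplus N}\oplus\HH^m$ we also fix a path $\nabla_s$ of quaternionic connections that starts at the given flat connection and ends at the pullback by $\theta$ of the flat connection on $V_0^{\oplus N}\oplus\HH^m$.

Let $(X,\s,h)$ be admissible. Choose a $\Gamma$-map $\widetilde X\to S^7$, and let $c:X\to B$ be its quotient. The connections $c^*\nabla_s$ give a path of operators $D_s$ with
\begin{equation}\label{eq: path}
D_0=D_V^{\oplus N}\oplus D_{\HH}^{\oplus m},\qquad D_1\cong D_{V_0}^{\oplus N}\oplus D_{\HH}^{\oplus m}.
\end{equation}
The image of $\varphi_0$ commutes with $j$. Hence multiplication by $j$ is a complex structure for which $D_{V_0}$ and $D_{\HH}$ are complex linear. Transport the complex orientation of $\det D_1$ back to $\det D_0$, and cancel the complex orientation of $\det D_{\HH}^{\oplus m}$. This orients $(\det D_V)^{\otimes N}$. Because $N$ is odd, it orients $\det D_V$.

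\begin{defi}
Let $\deg(X,\s,h)\in\Z$ be the degree of $\mathcal{SW}$ for this orientation.
\end{defi}

The orientation varies continuously with the metric and with $c$. Any two $\Gamma$-maps $\widetilde X\to S^7$ are equivariantly homotopic, since $S^7$ is 6-connected. So, by Fact \ref{fact: degree}, the number $\deg(X,\s,h)$ is invariant under orientation-preserving diffeomorphisms that respect $\s$ and $h$. The same fact gives
\begin{equation}\label{eq: psc}
\deg(X,\s,h)=\sign(D_s)\quad\text{for a metric of positive scalar curvature.}
\end{equation}

Now let $Y=S^3/\Gamma$, with either orientation and either spin structure. Let $h:\pi_1(S^1\times Y)\to\Gamma$ be the projection. Since $\Gamma$ acts trivially on $H^*(S^3;\R)$ and $\ell$ is nontrivial, we have $H^*(Y;\ell)=0$. So $(S^1\times Y,\s^\pm,h)$ is admissible.

\begin{lem}\label{lem: sign}
We have $\deg(S^1\times Y,\s^-,h)=+1$ and $\deg(S^1\times Y,\s^+,h)=-1$.
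\end{lem}

\begin{proof}
Use the product of a flat and a round metric, and take $c$ to factor through $Y$. Then $D_s=\partial_t+A_s$, where $t$ is the coordinate on $S^1$ and $A_s$ is a path of real self-adjoint operators on $Y$. We have
\[
\|(\pm\partial_t+A_s)\psi\|^2=\|\partial_t\psi\|^2+\|A_s\psi\|^2.
\]
For $\s^-$ it follows that every $D_s$ is invertible, so (\ref{eq: psc}) gives degree $+1$. For $\s^+$, the operator $D_s$ is the direct sum of $A_s$, acting on the spinors that are independent of $t$, and an invertible operator. So the degree is $(-1)^{\mathrm{SF}(A_s)}$. It remains to show that $\mathrm{SF}(A_s)$ is odd.

Integrating $\mathrm{ch}_2(\nabla_s)$ over $s\in I$ gives a 3-form on $B$. It is closed because $\nabla_0$ and $\nabla_1$ are flat, and it is exact because $H^3(B;\R)=0$. So its pullback to $Y$ has integral zero. By Fact \ref{fact: APS}, we have $\mathrm{SF}(A_s)=\pm N\rho$, where
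\[
\rho=\frac1{4qn}\sum_{g\ne1}\bigl(\chi_V(g)-\chi_{V_0}(g)\bigr)\frac{\kappa(g)}{\det(1-g)}.
\]

Both characters vanish on $a^rx^u$ for $u$ odd. For $g=a^rx^{2u}$, put $\alpha=\zeta^r$ and $z=\omega^u$. Then $g$ has eigenvalues $z\alpha^{\pm1}$, and by (\ref{eq: kappa}),
\[
\chi_V(g)-\chi_{V_0}(g)=(-1)^u(\alpha-\alpha^{-1})^2,\qquad\kappa(g)=(-1)^uz.
\]
In particular only the terms with $\alpha\neq1$ contribute. For such $\alpha$,
\begin{align*}
\sum_{z^{2q}=1}\frac{(\alpha-\alpha^{-1})\,z}{(1-z\alpha)(1-z\alpha^{-1})}
&=\sum_{z^{2q}=1}\Bigl(\frac1{1-z\alpha}-\frac1{1-z\alpha^{-1}}\Bigr)\\
&=\frac{2q}{1-\alpha^{2q}}-\frac{2q}{1-\alpha^{-2q}}=2q\,\frac{1+\alpha^{2q}}{1-\alpha^{2q}}.
\end{align*}
The contributions of $\alpha$ and $\alpha^{-1}$ to $\rho$ are equal. Therefore
\begin{equation}\label{eq: rho}
n\rho=\sum_{r=1}^{(n-1)/2}(\zeta^r-\zeta^{-r})\,\frac{1+\zeta^{2qr}}{1-\zeta^{2qr}}.
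\end{equation}
For example, $\rho=1/3$ when $\Gamma=Q_{12}$.

We work in the ring $R=\Z[1/n][\zeta]$. Each denominator in (\ref{eq: rho}) is a unit of $R$, because $\zeta^{2qr}$ is a nontrivial $n$-th root of unity. So each fraction is congruent to $1$ modulo $2R$, and
\[
n\rho\equiv\sum_{r=1}^{(n-1)/2}(\zeta^r+\zeta^{-r})=-1\pmod{2R}.
\]
Since $n$ and $N$ are odd and $2R\cap\Z=2\Z$, the integer $N\rho$ is odd.
\end{proof}

Next we show that a homotopy sphere summand has no effect on the degree. This is the usual vanishing argument for connected sums, and it requires no gluing of monopoles.

\begin{lem}\label{lem: sphere}
Let $(X,\s,h)$ be admissible, and suppose that $X$ has a metric of positive scalar curvature. For every homotopy 4-sphere $\Sigma$ we have
\[
\deg(X\#\Sigma,\s,h)=\deg(X,\s,h).
\]
\end{lem}

\begin{proof}
\emph{Metrics.} By \cite{GL}, the manifold $U_1=X\setminus\{\mathrm{pt}\}$ has a metric of positive scalar curvature with a round cylindrical end. By \cite{Maier,ADH}, $\Sigma$ has a metric without harmonic spinors. This condition is $C^1$-open, so we may take the metric to be flat near a point. A conformal change gives $U_2=\Sigma\setminus\{\mathrm{pt}\}$ a round cylindrical end. By conformal invariance, the Dirac operator of $U_2$ is invertible on $L^2$. Let $X_T\cong X\#\Sigma$ be the glued manifold. Let $K\subset U_2$ be a compact codimension-zero submanifold whose complement is the cylindrical end.

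\emph{Perturbation.} Let $\eta$ be an imaginary self-dual form supported in $K$. For $t\in[0,1]$, the ordinary Seiberg--Witten equations on $U_2$ with perturbation $t\eta$ have exactly one reducible solution of finite energy up to gauge, which we call $B_t$. The moduli space of irreducible finite-energy solutions has expected dimension $-1$. So we can choose $\eta$ small and generic such that (see \cite[Chapter 4]{Nicolaescu}):
\begin{enumerate}
\item there are no irreducible finite-energy solutions with perturbation $\eta$;
\item the Dirac operator of $B_t$ is invertible for all $t\in[0,1]$.
\end{enumerate}
We regard $\eta$ as an $i\ell$-valued form on $X_T$.

\emph{Solutions on $X_T$.} Suppose that $\mathcal{SW}(b_T,\psi_T)=(0,\eta,0)$ with $\psi_T\ne0$, for a sequence $T\to\infty$. Outside $K$, the scalar curvature is uniformly positive and $\eta$ vanishes. The Weitzenb\"ock formula and the maximum principle then show three things: $\|\psi_T\|_\infty$ is bounded, the maximum of $|\psi_T|$ is attained in $K$, and $|\psi_T|/\|\psi_T\|_\infty$ decays exponentially along the neck, uniformly in $T$. Hence $\|db_T\|^2_{L^2}=2\|d^+b_T\|_{L^2}^2$ is bounded.

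After gauge transformations, a subsequence converges on compact subsets of $U_2$ to a finite-energy solution. By (1), this solution is $(B_1,0)$. A further subsequence of $\psi_T/\|\psi_T\|_\infty$ converges to a nonzero, exponentially decaying harmonic spinor for $B_1$. This contradicts (2). So for large $T$ the only solution is the reducible one, $(b_T,0)$.

The connection $tb_T$ has self-dual curvature $t\eta$. The same limiting argument, applied to its harmonic spinors, shows that $D_V+tb_T$ is injective for all $t\in[0,1]$ when $T$ is large. It has index zero, so it is invertible. By Fact \ref{fact: degree}, the degree on $X_T$ is $+1$ for the tautological orientation.

\emph{The sign.} Take $c$ to be constant on the neck and on $U_2$. By Fact \ref{fact: gluing} and the previous step, $\deg(X\#\Sigma,\s,h)$ is the sign of the path (\ref{eq: path}) on $U_1$. This sign does not depend on $\Sigma$. Comparing with $\Sigma=S^4$ proves the lemma.
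\end{proof}

\begin{pro}\label{pro: key}
Let $Y$ be a closed irreducible spin 3-manifold, and let $\Sigma$ be a homotopy 4-sphere. Suppose that there is an orientation-preserving diffeomorphism
\[
F:(S^1\times Y)\#\Sigma\to S^1\times Y
\]
that induces the identity on $\Z\times\pi_1(Y)$ and satisfies $F^*\s^+\cong\s^-$. Then $Y$ is a lens space.
\end{pro}

\begin{proof}
We exclude types (2), (3) and (4) of Fact \ref{fact: types}. In type (4), Lemmas \ref{lem: sign} and \ref{lem: sphere} give
\[
-1=\deg(S^1\times Y,\s^+,h)=\deg((S^1\times Y)\#\Sigma,\s^-,h)=+1,
\]
which is absurd.

The other two types are excluded by a homotopy-theoretic obstruction, essentially that of Hendriks \cite{Hendriks}. The spin manifold $(S^1\times Y,\s^-)$ bounds $D^2\times Y$, and $\Sigma$ is spin null-bordant because its signature is zero. So the existence of $F$ implies that
\begin{equation}\label{eq: bordism}
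[S^1\times Y,\s^+]=0\quad\text{in }\Omega_4^{\mathrm{Spin}}(B\pi_1(Y)).
\end{equation}

In type (2) we have $B\pi_1(Y)=Y$. Taking the preimage of a regular value defines a homomorphism $\Omega_4^{\mathrm{Spin}}(Y)\to\Omega_1^{\mathrm{Spin}}=\Z/2$. It sends the class in (\ref{eq: bordism}) to the periodic circle, which is nonzero. This is a contradiction.

In type (3), lift $F$ to the cover corresponding to $\Z\times Q$, where $Q$ is a Sylow 2-subgroup. This replaces $\Sigma$ by a connected sum of copies of $\Sigma$, so we may assume that $Y=S^3/Q$. In the Atiyah--Hirzebruch spectral sequence, the class in (\ref{eq: bordism}) is represented by the mod 2 fundamental class of $Y$. This is the generator of $E^2_{3,1}=H_3(Q;\Z/2)=\Z/2$. The only differential that can hit it is $d_2:E^2_{5,0}\to E^2_{3,1}$, which is reduction mod 2 followed by the dual of $Sq^2:H^3(Q;\Z/2)\to H^5(Q;\Z/2)$ \cite{Teichner}. In $H^*(Q;\Z/2)$, the group $H^3$ is generated by a product of degree-one classes, and every product of four degree-one classes vanishes \cite[Chapter IV]{AM}. By the Cartan formula, $Sq^2$ vanishes on $H^3$. So the class survives, which contradicts (\ref{eq: bordism}).
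\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}

We may assume that $M$ is connected, and we fix an orientation. Let $\Psi$ be a smooth pseudo-isotopy from the identity to $f$. Then $f$ is homotopic to the identity. By Fact \ref{fact: twists}, after changing $\Psi$ by an isotopy we may assume that
\[
f=\prod_{i\in\mathcal I}\delta_i\prod_{j\in\mathcal J}\sigma_j,
\]
and that $\Psi$ equals the identity near $M\times\{0\}$ and $f\times\mathrm{id}$ near $M\times\{1\}$.

The existence of $\Psi$ implies that $f$ preserves every spin structure on $M$. The classes dual to the spheres of the $\sigma_j$ are linearly independent, so $\mathcal J$ is empty. If $M$ is prime, we are done by Fact \ref{fact: twists}. So assume that $M$ is not prime. Then $\pi_1(M)$ is a nontrivial free product, and its center is trivial.

Fix a spin structure on $M$, and lift $\Psi$ to the spin bundle of $M\times I$ so that the lift is the identity over $M\times\{0\}$. The map $f$ is the identity on $Y_i^\circ$, so over $Y_i^\circ\times\{1\}$ the lift is a sign $\varepsilon_i=\pm1$. Let $\varepsilon_0$ be the corresponding sign on the part of $S$ outside the collars. Then
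\begin{equation}\label{eq: signs}
\varepsilon_i=-\varepsilon_0\ \text{ for }i\in\mathcal I,\qquad \varepsilon_i=\varepsilon_0\ \text{ for }i\notin\mathcal I.
\end{equation}

\begin{lem}\label{lem: localize}
If $\varepsilon_i=-1$ for some $i\geq 1$, then $Y_i$ is a lens space.
\end{lem}

\begin{proof}
Write $Y=Y_i$, and choose a base point $p\in Y^\circ$. The projection of $\Psi(\{p\}\times I)$ to $M$ is a loop. Conjugation by this loop is $f_*$, which is the identity of $\pi_1(M,p)$. So the loop is central, and therefore null-homotopic.

Let $M'\to M$ be the covering corresponding to the subgroup $\pi_1(Y^\circ)$. It consists of one copy of $Y^\circ$ together with simply connected pieces, glued along spheres in the pattern of a tree. By Fact \ref{fact: types}, each of these pieces is $S^3$ or $\R^3$ with a locally finite family of open balls removed. Hence every compact subset of $M'$ lies in the interior of a compact submanifold $M''$ which is the union of $Y^\circ$ and a sphere with holes. Such an $M''$ embeds in $Y$ as the complement of finitely many balls, by an embedding that is the inclusion on $Y^\circ$. The spin structure of $M''$ extends uniquely over $Y$.

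Lift $\Psi$ to a diffeomorphism of $M'\times I$ that is the identity on $M'\times\{0\}$. Since the loop above is null-homotopic, this lift fixes $(p,1)$. It is therefore the identity near $Y^\circ\times\{1\}$ in $Y^\circ\times I$. It maps the compact set $Y^\circ\times I$ into $M''\times I$ for some $M''$ as above. Composing with $M''\subset Y$, we obtain an embedding
\[
e:Y^\circ\times I\to Y\times I
\]
with the following properties:
\begin{itemize}
\item $e$ is the inclusion near $Y^\circ\times\partial I$;
\item $e(\{p\}\times I)$ is homotopic to $\{p\}\times I$ relative to its endpoints;
\item the spin lift of $e$ that equals $+1$ over $Y^\circ\times\{0\}$ equals $\varepsilon_i=-1$ over $Y^\circ\times\{1\}$.
\end{itemize}

Let $W$ be the closure of the complement of the image of $e$. It meets that image in $e(S^2\times I)$, and $e$ identifies $\partial W$ with $\partial(D^3\times I)$. By van Kampen's theorem,
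\[
\pi_1(Y\times I)=\pi_1(Y^\circ)*\pi_1(W).
\]
The first factor already maps onto $\pi_1(Y\times I)$, so $W$ is simply connected. The Mayer--Vietoris sequence shows that $W$ is acyclic. So $\Sigma=W\cup-(D^3\times I)$ is a homotopy 4-sphere, and $W\cong(D^3\times I)\#\Sigma$ relative to the boundary.

It follows that $e$ extends to a diffeomorphism $(Y\times I)\#\Sigma\to Y\times I$ which is the identity on $Y\times\partial I$. Identifying the two ends gives a diffeomorphism $F:(S^1\times Y)\#\Sigma\to S^1\times Y$. By the first two properties of $e$, it induces the identity on fundamental groups. By the third, $F^*\s^+\cong\s^-$. Now apply Proposition \ref{pro: key}.
\end{proof}

We can now finish the proof. If $\varepsilon_0=+1$, then by (\ref{eq: signs}) and Lemma \ref{lem: localize}, $Y_i$ is a lens space for every $i\in\mathcal I$. So $f$ is isotopic to the identity by Fact \ref{fact: twists}. If $\varepsilon_0=-1$, then $Y_i$ is a lens space for every $i\notin\mathcal I$. By Fact \ref{fact: twists}, $f$ is isotopic to $\prod_{i\notin\mathcal I}\delta_i$, and this product is isotopic to the identity. \qed

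\begin{proof}[Proof of Corollary \ref{cor: twist}]
The topological pseudo-isotopy is given by \cite{KS}. Suppose there were a smooth one. We have $\delta=\delta_1$, so $\varepsilon_1=-\varepsilon_2$ by (\ref{eq: signs}). By Lemma \ref{lem: localize}, one of $Y_1,Y_2$ would then be a lens space.
\end{proof}

\subsection{Proof of Theorem \ref{thm: torus}}

The topological pseudo-isotopy of \cite{KS} gives a homeomorphism $M_\delta\cong S^1\times M$. We show that there is no diffeomorphism.

Put $\Gamma=Q_{12}$ and $Y=S^3/\Gamma$, and let $X$ be either of the two manifolds. It is the union of two copies $X_1,X_2$ of $S^1\times Y^\circ$, glued along $S^1\times S^2$. The gluing map is the identity for $S^1\times M$. For $M_\delta$ it is given by the loop of rotations, which exchanges the two spin structures of $S^1\times S^2$. So a spin structure $\s$ on $S^1\times M$ is periodic on both pieces or on neither. A spin structure on $M_\delta$ is periodic on exactly one piece.

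We have $\pi_1(X)=\Z\times(\Gamma_1*\Gamma_2)$ with $\Gamma_i\cong\Gamma$, and the center is $\Z$. Say that $h:\pi_1(X)\to\Gamma$ has \emph{type $i$} if it is an isomorphism on $\Gamma_i$ and kills both the center and the other free factor. For such $h$, the Mayer--Vietoris sequence shows that $(X,\s,h)$ is admissible. We claim that
\begin{equation}\label{eq: type}
\deg(X,\s,h)=\begin{cases}-1&\text{if $\s$ is periodic on }X_i,\\+1&\text{otherwise.}\end{cases}
\end{equation}

The manifold $X$ is a connected sum of two copies of $S^1\times Y$ along circles. By \cite{GL}, it has a metric of positive scalar curvature with an arbitrarily long neck on $S^1\times S^2$. Since $h$ has type $i$, we can take $c$ to be constant on the neck and on the other piece. By (\ref{eq: psc}) and Fact \ref{fact: gluing}, the degree does not change when the other piece is replaced by $S^1\times D^3$. This replacement gives $S^1\times Y$, so (\ref{eq: type}) follows from Lemma \ref{lem: sign}. That lemma holds for any identification of $\Gamma_i$ with $\Gamma$, because its proof uses only the characters of $V$ and $V_0$, and these are invariant under all automorphisms of $Q_{12}$.

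Choose $h_1$ and $h_2$ of types $1$ and $2$. By (\ref{eq: type}), for every spin structure $\s$,
\[
\deg(X,\s,h_1)\cdot\deg(X,\s,h_2)=\begin{cases}+1&\text{if }X=S^1\times M,\\-1&\text{if }X=M_\delta.\end{cases}
\]
Suppose that there is a diffeomorphism between the two manifolds. After composing with a reflection of $S^1$, we may assume that it preserves orientation. The induced isomorphism of fundamental groups preserves the center. It also permutes the conjugacy classes of $\Gamma_1$ and $\Gamma_2$, which are the two conjugacy classes of maximal finite subgroups. So it pulls $h_1,h_2$ back to homomorphisms of types $1$ and $2$, in some order. The two products above would then be equal, which is a contradiction. \qed

\end{document}
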